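\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,titlesec,amsmath,amssymb,amsthm,hyperref}
\titleformat{\subsection}[runin]{\bf}{\thesubsection.}{3pt}{}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{exm}{Example}[section]
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newcommand{\Hinf}{\mathbb{H}^\infty_{\mathbb{R}}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Aut}{\mathrm{Aut}}

\title{{\bf Hyperbolic embedding of groups of conformal dimension less than two}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every hyperbolic group whose boundary has conformal dimension less than two acts convex cocompactly on the infinite-dimensional real hyperbolic space. Such a group therefore acts properly and cocompactly on a proper $\CAT(-1)$ space, which answers a question of Gromov for this class. The hyperbolic space comes from a Lorentzian form on a weighted Sobolev space of the Cayley graph, modelled on Long's formula for the second intrinsic volume. The construction depends only on the graph, so it also applies to non-discrete automorphism groups.
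\end{abstract}

\tableofcontents

\section{Introduction}
Gromov asked whether every hyperbolic group is $\CAT(-1)$, that is, acts properly and cocompactly on a proper $\CAT(-1)$ space \cite[p.~193]{Gro93}; see \cite{DS26} for a recent account. This holds for several families with explicit presentations, such as hyperbolic Coxeter groups \cite{Mou88}. However, a recent preprint constructs a hyperbolic group that is not even $\CAT(0)$ \cite{Ope26a}. It remains to determine the groups for which the answer is positive, and it is natural to look for a criterion in terms of the boundary.

One source of $\CAT(-1)$ models is real hyperbolic space. Every hyperbolic group embeds quasi-isometrically in some $\mathbb{H}^n_{\mathbb{R}}$ \cite{BS00}, but property (T) prevents this from being done equivariantly in general. Equivariant embeddings were constructed for certain polygonal complexes in \cite{Kap05,DH13}, using hyperplanes and separability; see \cite{DFWZ23} for Wise's question about cubulated groups. Actions on the infinite-dimensional space $\Hinf$ were constructed for automorphism groups of trees \cite{BIM05} and for $\mathrm{PO}(n,1)$ \cite{MP14}.

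The \emph{conformal dimension} of a non-elementary hyperbolic group $\Gamma$ is the infimum of the numbers $Q$ such that $\partial\Gamma$ carries an Ahlfors $Q$-regular metric quasi-symmetric to a visual metric. It is a quasi-isometry invariant. When it is less than two, Bourdon showed that $\Gamma$ acts properly on a Hilbert space \cite{Bou16}. Under an additional planarity assumption on $\partial\Gamma$, Ha\"{\i}ssinsky showed that $\Gamma$ is virtually Kleinian \cite{Hai15}. Many groups in this range have the Menger curve as boundary, and to our knowledge it was not known whether all groups in the range are $\CAT(0)$. We settle Gromov's question for all of them.

\begin{theorem}\label{thm_group}
Let $\Gamma$ be a non-elementary hyperbolic group of conformal dimension less than $2$. Then $\Gamma$ acts faithfully by isometries on $\Hinf$, and acts properly and cocompactly on a closed, convex, locally compact subset of it. In particular, $\Gamma$ is $\CAT(-1)$.
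\end{theorem}

Our model is Long's hyperbolic embedding of infinite-dimensional convex bodies \cite{Lon23}, which extends work of Debin and Fillastre \cite{DF22}. Long writes the second intrinsic volume of a body $K$ in terms of its support function as
\[
V_2(K)=\pi\,\mathbb{E}\big[h_K^2-\|Dh_K\|^2\big].
\]
Once translations are factored out, this is a Lorentzian form on a Sobolev space, whose time direction is given by the constant functions. Its polarisation yields a kernel of hyperbolic type, and hence an embedding into $\Hinf$.

We carry this scheme over to a graph $X$. Given a vertex $o$, a number $\kappa>0$ and a positive function $\phi$ with $\phi(o)=1$, we consider the form
\begin{equation}\label{eq_intro}
L(u,u)=u(o)^2-\frac1\kappa\sum_{\text{edges }xy}\phi(x)\phi(y)\left(\frac{u(x)}{\phi(x)}-\frac{u(y)}{\phi(y)}\right)^2 .
\end{equation}
It is Lorentzian, with time direction $\phi$. In Long's setting the symmetry group fixes the time direction, whereas ours has to move it. The main point is that $\phi$ can be chosen so that \emph{the form $L$ does not depend on $o$}.

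To state the outcome, write $d$ for the graph distance and
\[
R(x,y)=\sup_f\frac{(f(x)-f(y))^2}{\sum_{\text{edges }zz'}(f(z)-f(z'))^2}
\]
for the \emph{free effective resistance} \cite{LP16}. The supremum is over the non-constant functions for which the denominator is finite.

\begin{theorem}\label{thm_graph}
Let $X$ be a connected graph of bounded degree, quasi-isometric to a group as in Theorem \ref{thm_group}. There are constants $\kappa_0,c,C>0$ with the following property. For each $0<\kappa\le\kappa_0$, there are an isometric action of $\Aut(X)$ on $\Hinf$ and an equivariant map $\iota:X\to\Hinf$ such that, for all vertices $x,y$,
\begin{gather}
c\kappa\, d(x,y)\le d_{\mathbb H}(\iota(x),\iota(y))\le C\sqrt\kappa\, d(x,y),\label{eq_bilip}\\
\Big|\log\cosh d_{\mathbb H}(\iota(x),\iota(y))-\frac\kappa2R(x,y)\Big|\le C\kappa^2d(x,y).\label{eq_asym}
\end{gather}
The closed convex hull of $\iota(X)$ is a proper metric space and lies within bounded distance of $\iota(X)$.
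\end{theorem}

The proof uses neither subgroups nor finite quotients. This matters because hyperbolic groups need not be residually finite, according to \cite{Ope26b}, and we do not know whether those of Theorem \ref{thm_group} are residually finite or cubulated.

The method gives nothing in conformal dimension $2$ or more, and the $\CAT(-1)$ spaces that it produces are not finite-dimensional. Infinite dimension is unavoidable in Theorem \ref{thm_graph} (Example \ref{exm_building}). For discrete groups we leave the following question open: \emph{can $\Hinf$ be replaced by some $\mathbb{H}^n_{\mathbb{R}}$ in Theorem \ref{thm_group}?}

\subsection*{Organisation of the article.} Section \ref{sec2} derives two analytic properties of $X$ from the dimension bound: a local projection onto gradients, and linear growth of $R$. Section \ref{sec3} constructs the weight $\phi$ and proves that $L$ is independent of the base point. Section \ref{sec4} proves both theorems and gives examples.

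\section{Graphs of conformal dimension less than two}\label{sec2}
Throughout, $X$ is as in Theorem \ref{thm_graph}, and we identify it with its vertex set. The letters $c,C$ denote positive constants which may change from line to line. They depend only on $X$ and on the choices made in Section \ref{sec2A}, and never on $\kappa$ or on a base point.

Orient each edge $a$ from $a^-$ to $a^+$. Let $E$ be the set of edges, and put $d(a,b)=d(a^-,b^-)$ for $a,b\in E$. For $f:X\to\mathbb R$, set
\[
Df(a)=f(a^+)-f(a^-),\qquad \bar f(a)=\tfrac12\big(f(a^+)+f(a^-)\big).
\]
Functions on $E$ of the form $Df$ are called \textbf{gradients}. Note that
\begin{equation}\label{eq_bar}
|\bar f(a)-\bar f(b)|\le (d(a,b)+1)\,\|Df\|_\infty .
\end{equation}
Finitely supported functions on $E$ are called \textbf{chains}. For vertices $x,y$, let $\gamma(x,y)$ be the chain of a fixed geodesic from $x$ to $y$, so that $\langle Df,\gamma(x,y)\rangle=f(y)-f(x)$. We extend $\gamma$ bilinearly to finitely supported measures on $X$.

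\subsection{Hyperbolic fillings.}\label{sec2A} By hypothesis, the boundary $Z=\partial X$ carries an Ahlfors $Q$-regular metric $\varrho$, quasi-symmetric to a visual metric, with $Q<2$. Rescale it to have diameter less than $1$. For $n\ge0$, let $Z_n$ be a maximal $2^{-n}$-separated subset of $Z$. Then $Z_0$ is a single point, and Ahlfors regularity gives
\begin{equation}\label{eq_count}
\#\big(Z_{n+k}\cap B(\xi,2^{1-n})\big)\le C2^{Qk}\qquad(\xi\in Z,\ n,k\ge0).
\end{equation}

The \textbf{hyperbolic filling} $V$ is the graph with vertices $(\zeta,n)$, where $\zeta\in Z_n$. Two distinct vertices $(\zeta,n)$ and $(\zeta',n')$ are adjacent if $|n-n'|\le1$ and the open balls $B(\zeta,2^{1-n})$ and $B(\zeta',2^{1-n'})$ meet. It is a hyperbolic graph of bounded degree, and $\varrho$ is a visual metric on its boundary \cite{BP03,BS18}. The quasi-symmetry between $\partial X$ and $\partial V$ is induced by a quasi-isometry \cite{Pau96,BS00}. Fix a quasi-isometry $x\mapsto(\xi_x,n_x)$ from $X$ to $V$, and a quasi-inverse $\sigma:V\to X$.

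For adjacent $x,y\in X$, we have
\begin{equation}\label{eq_adj}
|n_x-n_y|\le C,\qquad \varrho(\xi_x,\xi_y)\le C2^{-n_x}.
\end{equation}
Both maps have fibres of bounded cardinality. In particular, (\ref{eq_count}) gives
\begin{equation}\label{eq_countX}
\#\{x\in X: n_x=n+k,\ \xi_x\in B(\xi,2^{1-n})\}\le C2^{Qk}.
\end{equation}

For $\xi\in Z$, let $S_n(\xi)$ be the non-empty set of vertices $(\zeta,n)$ with $\varrho(\zeta,\xi)<2^{1-n}$. Distinct elements of $S_n(\xi)\cup S_{n+1}(\xi)$ are adjacent. If $\varrho(\xi,\xi')\le2^{-j}$, then $S_j(\xi)$ meets $S_j(\xi')$. Passing through a common vertex, we obtain
\begin{equation}\label{eq_dist}
d_V(v,v')\le n+n'-2j+2
\end{equation}
whenever $v\in S_n(\xi)$, $v'\in S_{n'}(\xi')$, $0\le j\le\min(n,n')$ and $\varrho(\xi,\xi')\le2^{-j}$.

Let $\mu_n(\xi)$ be the probability measure on $S_n(\xi)$ that gives $(\zeta,n)$ a mass proportional to $2-2^n\varrho(\zeta,\xi)$. The positive parts of these functions of $\xi$ are $2^n$-Lipschitz. At each point their sum is at least $1$, and boundedly many of them are non-zero. Hence
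\begin{equation}\label{eq_mu}
\|\mu_n(\xi)-\mu_n(\xi')\|_1\le C2^n\varrho(\xi,\xi').
\end{equation}

\subsection{A projection onto gradients.} We project a function on $E$ to a gradient by integrating it along averaged paths. Averaged paths of this kind appear in Mineyev's work \cite{Min01}. Here the dimension bound makes the resulting operator bounded on $\ell^2(E)$.

For a matrix $P$ indexed by $E\times E$ and a function $\chi:X\to\mathbb R$, write $P^\chi=e^{\bar\chi}Pe^{-\bar\chi}$, where the exponentials act by multiplication. We write $\|\cdot\|_s$ also for the operator norm on $\ell^s(E)$.

\begin{proposition}\label{prop_P}
There are constants $\eta_0,C_0>0$ and a matrix $P$, with finitely many non-zero entries in each row, such that the following hold.
\begin{enumerate}
\item[(i)] For every $\omega:E\to\mathbb R$, the function $P\omega$ is a gradient. If $\omega$ is a gradient, then $P\omega=\omega$.
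\item[(ii)] If $\|D\chi\|_\infty,\|D\chi'\|_\infty\le\eta_0$ and $s\in\{2,\infty\}$, then
\[
\|P^\chi\|_s\le C_0,\qquad \|P^\chi-P^{\chi'}\|_s\le C_0\|D(\chi-\chi')\|_\infty .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
For $x\in X$, define probability measures on $X$ by $p_n(x)=\sigma_*\mu_n(\xi_x)$ for $0\le n\le n_x$, and $p_{n_x+1}(x)=\delta_x$. The measure $p_0(x)$ is a point mass $\delta_{x_0}$ that does not depend on $x$. Put
\[
\tau_x=\sum_{n=0}^{n_x}\gamma\big(p_n(x),p_{n+1}(x)\big),\qquad (P\omega)(a)=\langle\omega,\tau_{a^+}-\tau_{a^-}\rangle .
\]
Then $P\omega$ is the gradient of $x\mapsto\langle\omega,\tau_x\rangle$. Moreover, $\langle Df,\tau_x\rangle=f(x)-f(x_0)$. This proves (i).

Let $a$ be an edge from $x$ to $y$, and let $m=\min(n_x,n_y)$. We write $\tau_y-\tau_x=\sum_{k\ge0}t_k(a)$ as follows. For $1\le k\le m$, set $n=m-k$ and
\[
t_k(a)=\gamma\big(p_n(y),p_{n+1}(y)\big)-\gamma\big(p_n(x),p_{n+1}(x)\big).
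\]
Let $t_0(a)$ collect the terms with $n\ge m$, and let $t_k(a)=0$ for $k>m$. Let $P_k$ be the matrix with rows $t_k(a)$, so that $P=\sum_kP_k$. We claim that
\begin{equation}\label{eq_schur}
\sum_b|P_k(a,b)|\le C2^{-k},\qquad \sum_a|P_k(a,b)|\le C2^{(Q-1)k},
\end{equation}
and that $P_k(a,b)=0$ when $d(a,b)>C(k+1)$.

For $k=0$, the chain $t_0(a)$ consists of boundedly many terms, all supported within bounded distance of $a$. The claim follows in this case.

Let $1\le k\le m$. By (\ref{eq_adj}) and (\ref{eq_dist}), the four measures occurring in $t_k(a)$ are supported within bounded distance of $\sigma(v)$, for any $v\in S_n(\xi_x)$. The vertex $\sigma(v)$ is within $C(k+1)$ of $x$, which gives the assertion about supports. By (\ref{eq_adj}) and (\ref{eq_mu}), we have $\|p_i(x)-p_i(y)\|_1\le C2^{-k}$ for $i=n,n+1$. The first bound in (\ref{eq_schur}) now follows from the bilinearity of $\gamma$.

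For the second bound, fix $b$. There are boundedly many vertices $v=(\zeta,n)$ for which $\sigma(v)$ is within the above bounded distance of $b$. If $P_k(a,b)\ne0$, then one of them satisfies $\xi_x\in B(\zeta,2^{1-n})$ and $n+k\le n_x\le n+k+C$. By (\ref{eq_countX}), there are at most $C2^{Qk}$ such edges $a$. Each entry is at most $C2^{-k}$, so the claim is proved.

By Schur's test, any matrix whose entries are dominated by those of $|P_k|$ has norm at most $C2^{-(1-Q/2)k}$, both on $\ell^2(E)$ and on $\ell^\infty(E)$. By (\ref{eq_bar}), the entries of $P_k^\chi$ are dominated by those of $e^{C\eta_0(k+1)}|P_k|$. Similarly, the entries of $P_k^\chi-P_k^{\chi'}$ are dominated by those of
\[
C(k+1)e^{C\eta_0(k+1)}\,\|D(\chi-\chi')\|_\infty\,|P_k| .
\]
Since $Q<2$, the resulting series in $k$ converge when $\eta_0$ is small enough. This proves (ii).
\end{proof}

\subsection{Effective resistance.} The following test functions are logarithms of Lipschitz functions on the boundary. That Lipschitz functions have finite energy when $Q<2$ is an observation of Bourdon and Pajot \cite{BP03}, and it also underlies \cite{Bou16}.

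\begin{proposition}\label{prop_R}
For all $x,y\in X$, we have $R(x,y)\ge c\,d(x,y)$.
\end{proposition}
\begin{proof}
Assume that $x\ne y$ and $n_x\le n_y$. Let $j$ be the largest integer such that $j\le n_x$ and $\varrho(\xi_x,\xi_y)\le2^{-j}$, and put $N=n_y-j$. By (\ref{eq_dist}), we have $d(x,y)\le C(N+1)$. If $N\le1$, it suffices to use the indicator function of $x$ as a test function. So let $N\ge2$.

Define
\[
r(z)=\varrho(\xi_z,\xi_y)+2^{-n_z}\qquad(z\in X),
\]
and let $f$ be the function $-\log_2r$ truncated to the interval $[j+1,n_y]$. Then $f(y)=n_y$. The maximality of $j$ gives $r(x)\ge2^{-j-1}$, so $f(x)=j+1$.

For adjacent $z,z'$, the bounds (\ref{eq_adj}) give $|r(z)-r(z')|\le C2^{-n_z}\le Cr(z)$, and the same holds with $z$ and $z'$ exchanged. Therefore
\[
|f(z)-f(z')|\le C2^{-n_z}/r(z).
\]
Group the vertices according to the integer $i\ge0$ for which $2^{-i}\le r(z)<2^{1-i}$. Only $N+C$ values of $i$ contribute to $\|Df\|_2^2$, because of the truncation. For a fixed $i$, we have $\xi_z\in B(\xi_y,2^{1-i})$ and $n_z=i+k$ for some $k\ge0$. By (\ref{eq_countX}), this value of $i$ contributes at most $C\sum_k2^{Qk}2^{-2k}\le C$. Hence $\|Df\|_2^2\le CN$, and $R(x,y)\ge(N-1)^2/(CN)\ge c\,d(x,y)$.
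\end{proof}

\section{Sobolev spaces and kernels of hyperbolic type}\label{sec3}

\subsection{Lorentzian Sobolev spaces.}\label{sec3A} Let $\mathcal H$ be a separable infinite-dimensional real Hilbert space. Equip $\mathbb R\oplus\mathcal H$ with the form $tt'-\langle w,w'\rangle$. The vectors $(t,w)$ of square $1$ with $t>0$ form the space $\Hinf$, and the form computes the hyperbolic cosine of the distance $d_{\mathbb H}$. This is a complete $\CAT(-1)$ space. The map $(t,w)\mapsto w/t$ identifies it with the open unit ball of $\mathcal H$, the \emph{Klein model}, in which geodesics are straight. A \textbf{kernel of hyperbolic type} on a set is the pull-back of $\cosh d_{\mathbb H}$ under a map to a real hyperbolic space \cite{MP19}.

Fix $\kappa>0$ and a vertex $o$. Let $\psi:X\to\mathbb R$ satisfy $\psi(o)=0$, and put $\phi=e^\psi$ and $D_\psi f=e^{\bar\psi}Df$. The square-summable functions of the form $D_\psi f$ make up a closed infinite-dimensional subspace $\mathcal H_\psi$ of $\ell^2(E)$. Let $\Pi_\psi$ be the orthogonal projection onto it. The vector
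\[
w_x=\Pi_\psi\big(e^{-\bar\psi}\gamma(o,x)\big)\in\mathcal H_\psi
\]
is characterised by $\langle w_x,D_\psi f\rangle=f(x)-f(o)$. Consequently, for every edge $a$,
\begin{equation}\label{eq_incr}
w_{a^+}-w_{a^-}=e^{-\bar\psi(a)}\,\Pi_\psi\delta_a .
\end{equation}
When $\psi=0$, we have $\|w_x\|^2=R(o,x)$.

Let $\mathbb D$ be the space of functions $u:X\to\mathbb R$ with $D_\psi(u/\phi)\in\ell^2(E)$. Equip it with the form (\ref{eq_intro}), that is,
\[
L(u,u')=u(o)u'(o)-\kappa^{-1}\big\langle D_\psi(u/\phi),D_\psi(u'/\phi)\big\rangle .
\]
The map $u\mapsto\big(u(o),\kappa^{-1/2}D_\psi(u/\phi)\big)$ identifies $(\mathbb D,L)$ with the Minkowski space $\mathbb R\oplus\mathcal H_\psi$. The associated Hilbert norm is given by $\|u\|^2=2u(o)^2-L(u,u)$.

Let $\beta_x\in\mathbb D$ be the element with coordinates $\phi(x)(1,-\sqrt\kappa\,w_x)$. Then
\begin{equation}\label{eq_repr}
L(\beta_x,u)=u(x)\qquad(u\in\mathbb D).
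\end{equation}
In particular, point evaluations are continuous, and $L$ has the reproducing kernel
\begin{equation}\label{eq_beta}
\beta(x,y)=\beta_x(y)=\phi(x)\phi(y)\big(1-\kappa\langle w_x,w_y\rangle\big).
\end{equation}
Note that $\beta_o=\phi$.

\begin{mydef}
The function $\psi$ is \textbf{balanced at $o$} if $\beta(x,x)=1$ for every $x$. Equivalently, the function
\[
F_\psi(x)=e^{-2\psi(x)}+\kappa\|w_x\|^2
\]
is identically $1$.
\end{mydef}

If $\psi$ is balanced, every $\beta_x$ lies in $\Hinf$, so $\beta$ is a kernel of hyperbolic type. On finite lattices, a similar diagonal condition occurs as the saddle point equation of the large-$N$ hyperbolic sigma model \cite{DNW08}.

\subsection{Locality.} With the constants of Proposition \ref{prop_P}, put $\theta=\min\{\eta_0/2,\,1/(4C_0)\}$. We call $\psi$ \textbf{slow} if $\|D\psi\|_\infty\le\theta/2$. The next lemma combines the Kerzman--Stein formula \cite{KS78} with the conjugation argument of Combes and Thomas \cite{CT73}.

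\begin{lemma}\label{lem_decay}
For slow $\psi,\psi'$ and edges $a,b$, we have
\begin{align*}
|\Pi_\psi(a,b)|&\le Ce^{-\theta d(a,b)},\\
|\Pi_\psi(a,b)-\Pi_{\psi'}(a,b)|&\le C\|D(\psi-\psi')\|_\infty\,e^{-\theta d(a,b)}.
\end{align*}
\end{lemma}
\begin{proof}
By Proposition \ref{prop_P}, the operator $A=P^\psi$ is a bounded idempotent on $\ell^2(E)$ with range $\mathcal H_\psi$. Thus $\Pi_\psi A=A$ and $\Pi_\psi A^{T}=\Pi_\psi$, which gives $\Pi_\psi(1+A-A^{T})=A$. Since $A-A^T$ is skew-adjoint, $1+A-A^T$ has an inverse of norm at most $1$. Hence $\Pi_\psi=A(1+A-A^T)^{-1}$.

Let $\chi$ be a bounded function with $\|D\chi\|_\infty\le\theta$. Conjugating the last identity gives
\[
e^{\bar\chi}\,\Pi_\psi\,e^{-\bar\chi}=P^{\psi+\chi}\Big(1+P^{\psi+\chi}-(P^{\psi-\chi})^T\Big)^{-1}.
\]
The operator in parentheses differs from $1+A-A^T$ by at most $2C_0\theta\le1/2$ in norm, so its inverse has norm at most $2$. Therefore the left-hand side has norm at most $2C_0$. By Proposition \ref{prop_P}(ii) and the identity $M^{-1}-M'^{-1}=M^{-1}(M'-M)M'^{-1}$, it changes by at most $C\|D(\psi-\psi')\|_\infty$ when $\psi$ is replaced by $\psi'$.

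Now take $\chi=\theta\min\{d(\cdot,b^-),d(a,b)\}$. Then $\bar\chi(a)-\bar\chi(b)\ge\theta(d(a,b)-1)$, and both estimates follow by looking at the $(a,b)$ entry.
\end{proof}

Define a function on edges by
\[
\omega_\psi(a)=e^{2\bar\psi(a)}\big(\|w_{a^+}\|^2-\|w_{a^-}\|^2\big).
\]

\begin{lemma}\label{lem_omega}
For slow $\psi,\psi'$ vanishing at $o$, we have
\[
\|\omega_\psi\|_\infty\le C,\qquad \|\omega_\psi-\omega_{\psi'}\|_\infty\le C\|D(\psi-\psi')\|_\infty .
\]
\end{lemma}
\begin{proof}
By (\ref{eq_incr}), we have $\omega_\psi(a)=e^{\bar\psi(a)}(w_{a^+}+w_{a^-})(a)$. Hence
\[
\omega_\psi(a)=\sum_{b\in E}\Pi_\psi(a,b)\,e^{\bar\psi(a)-\bar\psi(b)}\,\big(\gamma(o,a^+)+\gamma(o,a^-)\big)(b).
\]
The sum runs over two geodesics ending at $a$, so it contains boundedly many edges $b$ at each distance $n=d(a,b)$. By (\ref{eq_bar}), the exponential factor is at most $e^{\theta(n+1)/2}$. It changes by at most $(n+1)e^{\theta(n+1)/2}\|D(\psi-\psi')\|_\infty$ when $\psi$ is replaced by $\psi'$. Both bounds follow from Lemma \ref{lem_decay}, since $\sum_n(n+1)e^{-\theta n/2}<\infty$.
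\end{proof}

\subsection{Balanced weights.} Fix $0<\eta\le\theta/2$ such that $C_0(\cosh\eta-1)\le1/4$. From now on, $\kappa$ is assumed to be sufficiently small, independently of $o$. As in Kuranishi's method in deformation theory, we first solve a projection of the equation and then show that the full equation follows.

\begin{proposition}\label{prop_bal}
For every vertex $o$, there is a unique function $\psi$ that is balanced at $o$ and satisfies $\|D\psi\|_\infty\le\eta$. Moreover,
\begin{equation}\label{eq_grad}
2\sinh D\psi=\kappa\,\omega_\psi,\qquad \|D\psi\|_\infty\le C\kappa .
\end{equation}
\end{proposition}
\begin{proof}
Let $\mathcal B$ be the set of functions $\psi$ with $\psi(o)=0$ and $\|D\psi\|_\infty\le\eta$. It is complete for the distance $\|D(\psi-\psi')\|_\infty$. For $\psi\in\mathcal B$, set
\[
\Theta_\psi=\tfrac12e^{2\bar\psi}DF_\psi=\tfrac\kappa2\,\omega_\psi-\sinh D\psi .
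\]
This function is bounded, by Lemma \ref{lem_omega}. Since $F_\psi(o)=1$, the function $\psi$ is balanced if and only if $\Theta_\psi=0$.

We claim that $P\Theta_\psi=0$ already implies $\Theta_\psi=0$. Indeed, $e^{-2\bar\psi}\Theta_\psi$ is a gradient, so $P^{2\psi}\Theta_\psi=\Theta_\psi$. If $P\Theta_\psi=0$, then
\[
\|\Theta_\psi\|_\infty=\|(P^{2\psi}-P)\Theta_\psi\|_\infty\le2C_0\eta\,\|\Theta_\psi\|_\infty\le\tfrac14\|\Theta_\psi\|_\infty ,
\]
which proves the claim.

Let $\Phi(\psi)$ be the function that vanishes at $o$ and has gradient
\[
D\Phi(\psi)=D\psi+P\Theta_\psi=P\big(D\psi-\sinh D\psi+\tfrac\kappa2\,\omega_\psi\big).
\]
By the claim, the fixed points of $\Phi$ in $\mathcal B$ are exactly the balanced elements of $\mathcal B$. By Lemma \ref{lem_omega}, the map $\Phi$ is Lipschitz on $\mathcal B$ with constant at most $C_0(\cosh\eta-1+C\kappa)\le1/2$. Also $\|D\Phi(0)\|_\infty\le C\kappa\le\eta/2$. So $\Phi$ is a contraction of $\mathcal B$ and has a unique fixed point. Finally, (\ref{eq_grad}) follows from $\Theta_\psi=0$ and Lemma \ref{lem_omega}.
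\end{proof}

For this function $\psi$, the balance condition and (\ref{eq_beta}) give
\[
\beta(x,y)=\phi(x)\phi(y)\Big(\tfrac12\phi(x)^{-2}+\tfrac12\phi(y)^{-2}+\tfrac\kappa2\|w_x-w_y\|^2\Big).
\]
For an edge $a$, it follows from (\ref{eq_incr}) that $\beta(a^-,a^+)=\cosh D\psi(a)+\frac\kappa2\Pi_\psi(a,a)\le1+C\kappa$. Therefore
\begin{equation}\label{eq_step}
d_{\mathbb H}(\beta_{a^-},\beta_{a^+})\le C\sqrt\kappa\le\eta .
\end{equation}

\subsection{Change of base point.} The following proposition is the source of equivariance. Its proof uses a discrete form of the classical Picone identity.

\begin{proposition}\label{prop_base}
The space $\mathbb D$ and the form $L$ associated with the function of Proposition \ref{prop_bal} do not depend on $o$.
\end{proposition}
\begin{proof}
Let $\psi,\phi,\mathbb D,L,\beta$ be the objects based at $o$, and let $o'$ be another vertex. Put $\phi'=\beta_{o'}$. Thus $\phi'(x)=\cosh d_{\mathbb H}(\beta_{o'},\beta_x)$, and $\psi'=\log\phi'$ vanishes at $o'$. Since $\log\cosh$ is $1$-Lipschitz, (\ref{eq_step}) gives $\|D\psi'\|_\infty\le\eta$.

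Let $(\mathbb D',L')$ be the space constructed from $o'$ and $\psi'$ in Section \ref{sec3A}. It suffices to prove that $(\mathbb D',L')=(\mathbb D,L)$. Indeed, the two reproducing kernels then agree, so $\psi'$ is balanced at $o'$. By uniqueness, $\psi'$ is then the function given by Proposition \ref{prop_bal} for $o'$.

Put $h=\phi'/\phi$. The triangle inequality gives $|\log h|\le d_{\mathbb H}(\beta_o,\beta_{o'})$, so $h$ is bounded above and below by positive constants. Let $\mathcal A$ be the algebra of bounded functions $f$ with $D_\psi f\in\ell^2(E)$. It is unchanged when $\psi$ is replaced by $\psi'$. It contains $h$, because $\phi'\in\mathbb D$, and hence it contains $1/h$. Consequently $\phi\mathcal A=\phi'\mathcal A$. By truncation and dominated convergence, this space is dense in both $\mathbb D$ and $\mathbb D'$.

Let $u=\phi f$ with $f\in\mathcal A$. Expanding both sides shows that, on every edge,
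\begin{equation}\label{eq_picone}
\big(D_{\psi'}(u/\phi')\big)^2=(D_\psi f)^2-D_\psi h\cdot D_\psi(f^2/h).
\end{equation}
The function $u^2/\phi'=\phi f^2/h$ belongs to $\mathbb D$. We compute $L(\phi',u^2/\phi')$ in two ways, by (\ref{eq_repr}) and by the definition of $L$, and obtain
\[
u(o')^2=u(o)^2-\kappa^{-1}\big\langle D_\psi h,D_\psi(f^2/h)\big\rangle .
\]
Summing (\ref{eq_picone}) over all edges now gives
\[
L'(u,u)=u(o')^2-\kappa^{-1}\|D_\psi f\|_2^2+u(o)^2-u(o')^2=L(u,u).
\]

Hence $L=L'$ on $\phi\mathcal A$. On this subspace, the two squared Hilbert norms are $2u(o)^2-L(u,u)$ and $2u(o')^2-L(u,u)$. Point evaluations are continuous for both norms, so the norms are equivalent. Convergence in either norm implies pointwise convergence. By density, $\mathbb D=\mathbb D'$ and $L=L'$.
\end{proof}

\section{Geometry of the embedding}\label{sec4}
We now regard $\Hinf$ as the upper sheet of the hyperboloid in $(\mathbb D,L)$, and set $\iota(x)=\beta_x$.

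An automorphism $g$ of $X$ carries the balanced function at $o$ to the balanced function at $go$, by uniqueness. By Proposition \ref{prop_base}, the map $u\mapsto u\circ g^{-1}$ therefore preserves $\mathbb D$ and $L$. By (\ref{eq_repr}), it sends $\beta_x$ to $\beta_{gx}$. Hence $\Aut(X)$ acts on $\Hinf$ by isometries, and $\iota$ is equivariant.

\subsection{Distances.}

\begin{proposition}\label{prop_dist}
For all sufficiently small $\kappa$, the estimates (\ref{eq_bilip}) and (\ref{eq_asym}) hold.
\end{proposition}
\begin{proof}
By Proposition \ref{prop_base}, we may take $x$ as the base point $o$. Then $\log\cosh d_{\mathbb H}(\iota(x),\iota(y))=\psi(y)$. By (\ref{eq_grad}) and Lemma \ref{lem_omega},
\[
\big\|D\psi-\tfrac\kappa2\,\omega_0\big\|_\infty\le C\kappa^2 ,
\]
where $\omega_0$ corresponds to the zero weight and is the gradient of $R(o,\cdot)$. Summing along a geodesic from $o$ to $y$ gives (\ref{eq_asym}).

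Together with Proposition \ref{prop_R}, this shows that for small $\kappa$,
\begin{equation}\label{eq_growth}
\psi(y)\ge c\kappa\,d(o,y).
\end{equation}
Since $t\ge\log\cosh t$ for $t\ge0$, the lower bound in (\ref{eq_bilip}) follows. The upper bound follows from (\ref{eq_step}).
\end{proof}

\subsection{The convex hull.} Fix $\kappa$, and let $\mathcal C$ be the closed convex hull of $\iota(X)$ in $\Hinf$. The arguments below are standard; compare \cite{BIM05,MP14}.

\begin{proposition}\label{prop_hull}
The space $\mathcal C$ is proper and lies within bounded distance of $\iota(X)$.
\end{proposition}
\begin{proof}
In the Klein model centred at $\iota(o)$, the point $\iota(x)$ is $-\sqrt\kappa\,w_x$. Suppose that $y$ lies on a geodesic from $o$ to $x$, with $d(o,y)=n$. By (\ref{eq_incr}) and (\ref{eq_growth}),
\begin{equation}\label{eq_net}
\|w_x-w_y\|\le\sum_{k\ge n}e^{-c\kappa k}.
\end{equation}
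Balls in $X$ are finite, so the set $\{-\sqrt\kappa\,w_x:x\in X\}$ is totally bounded. By Mazur's theorem, its closed convex hull $K$ in $\mathcal H_\psi$ is compact. A closed hyperbolic ball about the origin is a Hilbert ball of radius less than $1$, on which the two metrics are equivalent. Its intersection with $\mathcal C$ is a closed subset of $K$, and hence is compact. So $\mathcal C$ is proper.

For the second assertion, it suffices to consider a point $p\in\Hinf\setminus\iota(X)$ of the form $p=\sum_it_i\,\iota(x_i)$, where the sum is finite and $t_i>0$. Write
\[
\iota(x_i)=(\cosh r_i)\,p+(\sinh r_i)\,\nu_i ,
\]
where $r_i>0$ and $\nu_i$ is a unit tangent vector at $p$. Then $\sum_it_i(\sinh r_i)\,\nu_i=0$. Hence two of these vectors, say $\nu_i$ and $\nu_j$, make an angle of at least $\pi/2$. The law of cosines gives $\cosh d_{\mathbb H}(\iota(x_i),\iota(x_j))\ge\cosh r_i\cosh r_j$, so that
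\[
r_i+r_j-d_{\mathbb H}(\iota(x_i),\iota(x_j))\le2\log2 .
\]
Thus $p$ lies within a universal distance of the geodesic from $\iota(x_i)$ to $\iota(x_j)$. By (\ref{eq_bilip}) and the stability of quasi-geodesics \cite[III.H.1.7]{BH99}, this geodesic stays within a distance of $\iota(X)$ that is bounded independently of its endpoints.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_graph}]
The action and the equivariant map were constructed at the beginning of this section. Their remaining properties are Propositions \ref{prop_dist} and \ref{prop_hull}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_group}]
Apply Theorem \ref{thm_graph} to a Cayley graph $X$ of $\Gamma$. By (\ref{eq_bilip}), the action of $\Gamma$ on $\Hinf$ is faithful and metrically proper. The set $\mathcal C$ is invariant, closed and convex, so it is a $\CAT(-1)$ space. It is proper and lies within bounded distance of the orbit $\iota(X)$. Hence $\Gamma$ acts on it properly and cocompactly.
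\end{proof}

\begin{rem}
By (\ref{eq_net}), the set $\{w_x:x\in X\}$ is covered by polynomially many (in $1/\varepsilon$) balls of radius $\varepsilon$. By Dudley's entropy bound \cite{Dud67}, the body $K$ is Gaussian bounded. The $\CAT(-1)$ model of $\Gamma$ is therefore the part of the Klein ball lying in a convex body of the kind studied in \cite{Lon23}.
\end{rem}

\subsection{Examples.}

\begin{exm}[Trees]
If $X$ is a tree, then $\Pi_\psi$ is the identity, and $\omega_\psi=1$ on edges oriented away from $o$. Equation (\ref{eq_grad}) gives $\psi=t\,d(o,\cdot)$, where $2\sinh t=\kappa$. Hence $\beta(x,y)=e^{t\,d(x,y)}$, which is the kernel of Burger, Iozzi and Monod \cite{BIM05}.
\end{exm}

\begin{exm}[Bourdon buildings]\label{exm_building}
For $p\ge5$ and $q\ge3$, let $I_{p,q}$ be the Fuchsian building whose chambers are regular right-angled $p$-gons, with $q$ chambers at each edge. It admits uniform lattices. Its boundary is a Menger curve of conformal dimension
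\[
1+\frac{\log(q-1)}{\cosh^{-1}\big((p-2)/2\big)},
\]
see \cite{Bou97}. This is less than $2$ exactly when $q\le p-2$. In that range, Theorem \ref{thm_graph} applied to the $1$-skeleton gives a convex cocompact action of the full group $\Aut(I_{p,q})$ on $\Hinf$.

The vertices admit no injective equivariant map to a finite-dimensional hyperbolic space. Otherwise, the images of finitely many vertices would span the same subspace as the whole image, and the pointwise stabiliser of these vertices would be trivial. This is impossible, because $\Aut(I_{p,q})$ is not discrete.
\end{exm}

\end{document}
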